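# Second-order spectral convergence and Gaussian fluctuations for graph Laplacians of bounded mean degree on closed manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a random geometric graph with $n$ points on a closed $d$-dimensional manifold, with a non-uniform sampling density and bounded mean degree anywhere above the percolation threshold. We prove that the Laplacian eigenvalues of its giant component converge to those of a homogenized operator at the rate $n^{-1/2}+n^{-2/d}$, up to a factor $n^{o(1)}$. The bias is of second order in the connection radius. For $d=2,3$ we prove a nondegenerate central limit theorem centred at the limiting eigenvalue, with multiplicities allowed.

## 1. Introduction

### 1.1 Setting and result

Let $(M,g)$ be a smooth, closed, connected Riemannian manifold of dimension $d\ge2$. Let $\mathsf d$ be either its geodesic distance or the Euclidean distance in a smooth isometric embedding.

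The *Gilbert graph* joins points of a Poisson process of intensity $\alpha$ on $\mathbb R^d$ that are at distance at most $1$. For $\alpha>\alpha_c(d)$ it has a unique infinite component $\mathcal C_\infty$. Its density and effective conductivity are
$$
m(\alpha)=\mathbb E\,\#(\mathcal C_\infty\cap[0,1)^d),\qquad
a(\alpha)=\inf_\phi\ \frac12\,\mathbb E\sum_{x\in\mathcal C_\infty\cap[0,1)^d}\ \sum_{y\sim x}\big(y_1-x_1+\phi(y)-\phi(x)\big)^2 ,
$$
where the infimum is over bounded stationary functions $\phi$.

Fix a smooth function $\rho:M\to(\alpha_c,\infty)$. Take a Poisson process on $M$ of intensity $\varepsilon^{-d}\rho\,d\mathrm{vol}$, and join $x$ to $y$ when $\mathsf d(x,y)\le\varepsilon$. The expected number of points is $n=\varepsilon^{-d}\int\rho$. On the largest component $\mathcal C$, put
$$
Lv(x)=\sum_{y\sim x}(v(x)-v(y)),\qquad (v,w)=\varepsilon^d\sum_{x\in\mathcal C}v(x)w(x).
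$$
Let $\lambda^\varepsilon_0\le\lambda^\varepsilon_1\le\cdots$ be the eigenvalues of $\varepsilon^{-2}L$, with $\lambda_j^\varepsilon=0$ if $j\ge\#\mathcal C$. For a function $q$ of the intensity, define
$$
\mathcal A[q]u=-\frac1{m(\rho)}\operatorname{div}\big(q(\rho)\nabla u\big).
$$
Let $(\lambda_j,u_j)_{j\ge0}$ be the eigenpairs of $\mathcal A[a]$, orthonormal in $L^2(m(\rho)\,d\mathrm{vol})$. For constant $\rho$, this operator is a constant multiple of the Laplace–Beltrami operator.

**Theorem.** *The functions $m$ and $a$ are positive and $C^\infty$ on $(\alpha_c,\infty)$. Let $\lambda>0$ be an eigenvalue of $\mathcal A[a]$ with eigenspace $E$, and let $J=\{j:\lambda_j=\lambda\}$. Fix $\gamma,p>0$.*

**(A) Rate.** *With probability at least $1-C\varepsilon^p$, for every $j\in J$ and every unit eigenvector $v$ belonging to $\lambda_j^\varepsilon$,*
$$
|\lambda^\varepsilon_j-\lambda|\le\varepsilon^{-\gamma}\big(\varepsilon^{d/2}+\varepsilon^2\big),\qquad
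\min_{u\in E}\ \max_{x\in\mathcal C}|v(x)-u(x)|\le\varepsilon^{1-\gamma}.
$$
*The same holds for $n$ independent points with density proportional to $\rho$.*

**(B) Second-order bias.** *In every dimension,*
$$
\Big|\mathbb E\sum_{j\in J}(\lambda_j^\varepsilon-\lambda)\Big|\le C\varepsilon^{2-\gamma}.
$$

**(C) Fluctuations.** *If $d\in\{2,3\}$, then $\varepsilon^{-d/2}(\lambda^\varepsilon_j-\lambda)_{j\in J}$ converges in law to the ordered eigenvalues of a centred Gaussian symmetric form $Z$ on $E$. For every nonzero $u\in E$,*
$$
\operatorname{Var}Z(u,u)\ge\int_M\rho\,\big(a'(\rho)|\nabla u|^2-\lambda m'(\rho)u^2\big)^2>0 .
$$

### 1.2 Previous results and what is new

*Bounded degree.* Armstrong and Venkatraman [AV1, AV2] obtained the eigenvalue rate $\varepsilon$, with a logarithmic correction for $d=2$. Their setting is a Euclidean domain with constant intensity and Dirichlet conditions. They remark that their methods should extend to manifolds. They also note that simulations on the sphere [CG] suggest second-order convergence for sparse graphs, and leave its explanation open. For the giant component on a manifold, Dubin, Gorski and Michelen [DGM] proved convergence of the graph metric.

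*Growing degree.* Up to logarithms, the eigenvalue rates $n^{-1/(2d)}$ [GGHS], $n^{-1/(d+4)}$ [CG] and $n^{-2/(d+4)}$ [GLV] are known on closed manifolds. The last is the best we know of for the unnormalized Laplacian, and it uses degrees of order $n^{4/(d+4)}$. The central limit theorems of [LGLS] and [BP] need polynomially growing degrees. Both papers point out that they cannot centre at the limiting eigenvalue.

*Related models.* Duerinckx [D] proved an eigenvalue central limit theorem for stationary, uniformly elliptic operators. Gu and Zhao [GZ] proved smoothness of the conductivity for Bernoulli percolation.

The theorem answers the eigenvalue question of [AV2], up to factors $\varepsilon^{-\gamma}$. Second-order convergence holds in mean for all $d$. It holds for a single sample exactly when $d\ge4$. For $d=2,3$ the error of a single sample has exact order $n^{-1/2}$. The exponent in (A) is better than $2/(d+4)$ in every dimension, and the graph has only $O(n)$ edges.

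For non-constant $\rho$ the limit operator differs from the one for dense graphs. We do not track the dependence of constants on $\lambda$, and we prove no lower bound for $d\ge4$. The minimax bound of [GLV] includes the $H^1$ error of eigenfunctions, so it does not conflict with (A).

### 1.3 Method

A two-scale expansion would differentiate correctors with respect to the local density and metric. Changing these parameters changes the graph, so we work instead with the averaged resolvent (compare [B]).

The averaged resolvent satisfies an exact Riccati equation in the spectral parameter $\mu$, with a covariance operator $K_\mu$ as its source. We bound $K_\mu$ by essentially $\mu$, for all laws close to that of a Gilbert graph. Interpolation then gives the same bound for its derivatives with respect to the law. Curvature is handled by inserting pairs of points with a prescribed edge. Reflection symmetry removes the first-order term, and integrating the equation gives the theorem.

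The regularity step adapts the compactness method of [AL] and the approach to percolation of [AD, AV1]. The resampling estimates are in the spirit of [GO].

We use the Mecke formula and Poisson perturbation formula [LP], the Carne–Varopoulos bound [LyP], and one percolation theorem, due to Penrose and Pisztora [PP].

> **(PP)** Fix $\alpha>\alpha_c$ and $c\in(0,1)$. With probability tending to one as $s\to\infty$, the Gilbert graph induced on a cube of side $s$ has exactly one component of diameter at least $cs$, and this component comes within $cs$ of every point of the cube.

## 2. Conventions and local models

Put $N=1/\varepsilon$, and let $h$ be a power of two with $(\log N)^2\le h<2(\log N)^2$. A quantity is *negligible* if it is $O(N^{-p})$ for every $p$. An event holds *with overwhelming probability* (w.o.p.) if its complement has negligible probability.

We write $X\lesssim Y$, or $X=O_*(Y)$, if $|X|\le C_\gamma N^\gamma Y$ for every $\gamma>0$. For random quantities this is required w.o.p. The observables below are bounded by polynomials in $N$ and the number of vertices. For deterministic $Y\ge N^{-C}$, such a bound is therefore equivalent to the same bound in every $L^p$, $p<\infty$.

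**Lemma 1 (interpolation).** *Let $\Phi$ be a smooth map from an interval of length at least $1/h$ to a Banach space. Suppose that $\|\Phi\|\lesssim b$ with $b\ge N^{-C}$, and that $\|\Phi^{(k)}\|\le C_kN^C$ for all $k$, with $C$ independent of $k$. Then $\|\Phi^{(j)}\|\lesssim b$ for every $j$.*

*Proof.* Taylor's formula and the equivalence of norms on polynomials of degree less than $k$ give
$$
\|\Phi^{(j)}\|\le C_k\big(t^{-j}\sup\|\Phi\|+t^{k-j}\sup\|\Phi^{(k)}\|\big)
$$
for any $t$ at most the length of the interval. Take $t=N^{-\gamma}$ and then $k$ large. ∎

In particular, suppose $f_N\to f$ uniformly at a polynomial rate and $\|f_N\|_{C^k}\le C_kN^C$ for all $k$. Applying the lemma to $f_{2N}-f_N$ shows that $f$ is smooth and that the rate holds in every $C^k$, in the sense of $\lesssim$.

### 2.1 Models

Fix a compact interval $\mathcal I\subset(\alpha_c,\infty)$ with $\rho(M)$ in its interior. Through Section 5 we work on the torus $\mathbb T=\mathbb R^d/\lceil N\rceil\mathbb Z^d$.

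A *particle* is either a point $x$ or a *dumbbell* $(x,y,\iota)$, where $0<|x-y|\le2$ and $\iota\in\{0,1\}$. A dumbbell has two vertices, which are adjacent exactly when $\iota=1$. For a signed measure $\sigma$ on particles, $\|\sigma\|$ is the least constant such that
$$
\int\#(\text{vertices of }\omega\text{ in }B)\,|\sigma|(d\omega)\le\|\sigma\|\,|B|\quad\text{for all Borel }B .
$$

A *model* consists of $\alpha\in\mathcal I$, a Poisson process of particles with intensity $\nu=\alpha\,dx+\sigma\ge0$, and a symmetric $C^1$ function $\vartheta$ on $\{|x-y|\le2\}$. Vertices of different particles are adjacent when
$$
|x-y|\le2\quad\text{and}\quad|x-y|^2+\vartheta(x,y)\le1 .
$$
The *size* of the model is $\|\sigma\|+\|\vartheta\|_{C^1}$. The model is *admissible* if its size is at most $2/h$.

All estimates are uniform over admissible models. The estimates on the random graph also allow a bounded number of additional deterministic particles, uniformly in their positions.

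From now on, $\mathcal C$ denotes the set of vertices joined by a path to a vertex at distance at least $2h$. This local definition agrees w.o.p. with the original one, as shown below. Let $\pi y$ be a nearest vertex of $\mathcal C$ to $y$, and extend functions on $\mathcal C$ by $v(y)=v(\pi y)$. If $\mathcal C$ is empty, the extension is zero.

Let $\mathcal E_B(v)$ be the sum of $(v(x)-v(y))^2$ over edges of $\mathcal C$ in $B$. We call $v$ *harmonic in $B$* if $Lv=0$ on $\mathcal C\cap B$.

### 2.2 Geometry

For a lattice point $z$, let $U(z,r)$ be the event that:

1. some path joins $B(z,r)$ to the complement of $B(z,4r)$;
2. any two paths of diameter at least $r$ in $B(z,10r)$ are connected within $B(z,20r)$.

**Lemma 2.** *For $r\le h$, $\mathbb P(U(z,r)^c)\le Ce^{-cr}$. For the Gilbert graph on $\mathbb R^d$ this holds for all $r$.*

*Proof.* By compactness of $\mathcal I$, it suffices to consider $\alpha$ near a fixed $\alpha_0$. Tile space by blocks of side $s$. Call a block *open* if the graph in the concentric cube of side $5s$ has exactly one component of diameter at least $s/2$, and this component meets the block. The components of adjacent open blocks are connected to each other. A path of diameter at least $2s$ that meets an open block meets its component.

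On a set of diameter $O(s)$ away from the deterministic particles, the graph can be coupled to the Gilbert graph of intensity $\alpha_0$ with failure probability at most
$$
C_s(|\alpha-\alpha_0|+1/h).\tag{2.1}
$$
By (PP), we can therefore fix $s$ and a neighbourhood of $\alpha_0$ so that blocks are open with probability as close to one as we wish. The block process has bounded range of dependence, and the deterministic particles affect boundedly many blocks. By the Peierls bound, except with probability $Ce^{-cr}$, every $*$-connected cluster of closed blocks meeting $B(z,20r)$ has diameter at most $r/100$.

Fill the holes of these clusters. The exterior boundary of a filled cluster is open and connected [T]. Any two remaining blocks in $B(z,11r)$ are thus joined by open blocks in $B(z,12r)$, by detouring along such boundaries. A path of diameter $r$ cannot stay inside the filled clusters. Both parts of $U(z,r)$ follow. ∎

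Thus, w.o.p., all the events $U(z,h)$ hold and every unit cell contains at most $h$ vertices. We call such a configuration *regular*. In a regular configuration, $\mathcal C$ is connected and meets every $B(z,h)$, and every other component has diameter less than $h$. In particular $\mathcal C$ is the largest component.

Let $r(z)$ be the least power of two $r\ge10d$ such that $U(z,r')$ holds for all powers of two $r'\in[r,h]$. In a regular configuration, chaining these events shows that $\mathcal C$ meets $B(z,r(z))$. It also shows that the vertices of $\mathcal C\cap B(z,5r(z))$ are connected within $B(z,20r(z))$. On the cell $z+[0,1)^d$, define
$$
O_v=\operatorname*{osc}_{\mathcal C\cap B(z,5r(z))}v,\qquad W=r(z)^d\,\big(1+\#\{\text{vertices in }B(z,20r(z))\}\big)^2 .
$$
The quantity $O_v$ bounds the oscillation of the extended function on $B(z,10d)$. The weight $W$ has bounded moments of all orders, and $W\le h^C$ in a regular configuration.

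Apply Cauchy–Schwarz along a path, and note that $\sum_z r(z)^{-2d}\mathbf 1_{|z-x|\le20r(z)}\le C$ for every $x$. For concentric balls with $r\ge h^2$, this gives
$$
\int_{B_r}W^{-2}O_v^2\le C\,\mathcal E_{B_{2r}}(v).\tag{2.2}
$$

For the Gilbert graph on $\mathbb R^d$ we use the same definitions with $h=\infty$ and $\mathcal C=\mathcal C_\infty$. Almost surely, (2.2) then holds for all large balls about the origin, and $\max_{B_r}W=r^{o(1)}$.

## 3. A Lipschitz estimate for all admissible models

**Proposition 3.** *Simultaneously for all $x$, all $h^3\le r\le N/10$ and all $v$ harmonic in $B(x,r)$,*
$$
\operatorname*{osc}_{B(x,h^2)}v\lesssim\big(r^{-d}\mathcal E_{B(x,r)}(v)\big)^{1/2}.
$$

*Proof.* **Step 1: compactness.** Define $q>2$ by $1/q=1/2-1/(4d)$, with conjugate exponent $q'$. Consider a sequence with $r\to\infty$ for which (2.2) holds and
$$
r^{-d}\int_{B_r}W^{4d}\le C,\qquad\max_{B_r}W=r^{o(1)},\qquad\mathcal E_{B_{2r}}(v)\le r^d .
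$$
Hölder's inequality bounds $O_v(r\,\cdot)$ in $L^{q'}(B_1)$. Since $O_v$ is constant on cells, the inclusion $\ell^2\subset\ell^q$ gives $\|O_v(r\,\cdot)\|_{L^q(B_1)}\le r^{1/4+o(1)}$.

A unit-scale mollification $\tilde v$ satisfies $|\nabla\tilde v|+|v-\tilde v|\le CO_v$. By Rellich's theorem, after subtracting constants and passing to a subsequence,
$$
r^{-1}v(r\,\cdot)\to V\ \text{ and }\ r^{-1}O_v(r\,\cdot)\to0\ \text{ in }L^q(B_1),\qquad\|\nabla V\|_{L^{q'}(B_1)}\le C.\tag{3.1}
$$

**Step 2: flux and gradient for the Gilbert graph.** Fix $\alpha_0$ and write $a=a(\alpha_0)$. Give stationary antisymmetric edge fields the Hilbert norm that appears in the definition of $a$. Write $\nabla v(x,x')=v(x')-v(x)$.

If $v=x_1+\phi$ with $\phi$ bounded and stationary, then the argument for (2.2) and stationarity give
$$
1=\mathbb E[v(\pi e_1)-v(\pi0)]\le\mathbb E\,O_v(0)\le C\|\nabla v\|.
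$$
Hence $a>0$.

Let $\xi$ be the element of least norm in the closure of the fields $\nabla(x_1+\phi)$. It is divergence free. By orthogonality and reflection symmetry, the cell sum $\frac12\sum_{x\in\text{cell}}\sum_{x'\sim x}\xi(x,x')(x'-x)$ has mean $ae_1$. The cell sum of $|\xi|$ has a finite $q'$-th moment, since $q'<2$.

Fix $0\le\zeta\in C_c^\infty(B_{1/2})$ with integral one, and put $\zeta_s=s^{-d}\zeta(\cdot/s)$. Define the averaged flux
$$
j_v(y)=\sum_{\{x,x'\}\text{ edge}}\tfrac12\big(\zeta_s(y-x)+\zeta_s(y-x')\big)(x'-x)\,(v(x')-v(x)).
$$
Call $y$ *$\kappa$-good* if every $v$ harmonic in $B(y,2s)$ satisfies
$$
|j_v(y)-a\nabla(\zeta_s*v)(y)|\le\kappa\,\big(s^{-d}\mathcal E_{B(y,2s)}(v)\big)^{1/2}.
$$
We claim that, almost surely, the origin is $\kappa$-good for all large $s$. The proof is the div–curl argument of Murat and Tartar.

Take $s\to\infty$ and harmonic functions with $\mathcal E_{B_{2s}}(v)\le s^d$. Step 1 applies by the ergodic theorem. Put $\chi=\zeta_s(-\,\cdot)$, and let a bar denote the mean over the two ends of an edge. The first component of $j_v(0)$ is $\sum\bar\chi\,\nabla v\,\nabla x_1$.

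Choose a bounded $\phi$ with $\|\nabla x_1+\nabla\phi-\xi\|\le\delta$. Replacing $\nabla x_1$ by $\xi-\nabla\phi$ changes the sum by at most $C\delta+o(1)$. Since $\nabla v$ and $\xi$ are divergence free,
$$
\sum\bar\chi\,\nabla v\,\nabla\phi=-\sum\bar\phi\,\nabla v\,\nabla\chi=O(1/s),\qquad
\sum\bar\chi\,\nabla v\,\xi=-\sum\bar v\,\xi\,\nabla\chi .
$$
By the ergodic theorem, the rescaled cell sums of $\frac12\xi(x,x')(x'-x)$ converge weakly in $L^{q'}$ to $ae_1$. Together with (3.1), this shows that the last expression equals $a\,\partial_1(\zeta_s*v)(0)+o(1)$. Let $\delta\to0$, and treat the other components in the same way. This proves the claim.

**Step 3: transfer to admissible models.** If $r(z)\le s/100$ throughout $B(y,3s)$, then goodness of $y$ can be read off the graph in $B(y,10s)$. By Lemma 2, Step 2 and (2.1), for each $\kappa$ we can thus fix $s$ and a neighbourhood of $\alpha_0$ such that $y$ is $\kappa$-good with probability at least $1-\kappa$. This holds for large $N$, unless $y$ is near a deterministic particle.

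Both $W$ and the indicator of goodness agree w.o.p. with variables that are bounded by $h^C$ and have range of dependence $Ch$. Split the cells into $O(h^d)$ independent families and apply Hoeffding's inequality. For fixed $\gamma>0$, w.o.p. every ball $B$ of radius between $N^\gamma$ and $N/10$ satisfies
$$
\int_BW^{4d}\le C|B|,\qquad|\{y\in B\text{ not }\kappa\text{-good}\}|\le C\kappa|B|.\tag{3.2}
$$
Here $C$ does not depend on $\kappa$.

**Step 4: one scale.** Put $\mathsf e(r)=r^{-d}\mathcal E_{B_{2r}}(v)$. We claim that there is a constant $C_0$ with the following property. For each $\theta\in(0,1/100)$ there is $\kappa>0$ such that, for large $N$ and regular configurations satisfying (3.2),
$$
\mathsf e(\theta r)\le C_0\,\mathsf e(r)\quad\text{whenever $v$ is harmonic in $B_{2r}$ and }\theta r\ge N^\gamma.\tag{3.3}
$$
Otherwise there are counterexamples with $\mathsf e(r)=1$, $\kappa\to0$ and $s/r\to0$. Extract a limit $V$ as in (3.1). Testing $Lv=0$ against $r\psi(\cdot/r)$, where $\psi\in C_c^\infty(B_1)$, gives
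$$
\int\nabla\psi(y)\cdot j_v(ry)\,dy=O(s/r).
$$
The fields $j_v$ and $\nabla(\zeta_s*v)$ are bounded by local averages of the cell sums of $|\nabla v|$ and of $O_v$, respectively. After rescaling, they are therefore bounded in $L^{q'}$ on the support of $\psi$, uniformly in $s$.

Replacing $j_v$ by $a\nabla(\zeta_s*v)$ costs $O(\kappa)$ on the good set and $O(\kappa^{1/q})$ on its complement. Hence $\Delta V=0$, and so $|\nabla V|\le C$ on $B_{1/2}$. Caccioppoli's inequality gives
$$
\mathsf e(\theta r)\le C(\theta r)^{-d-2}\int_{B_{5\theta r}}W\big(|v-rV(0)|^2+O_v^2\big).
$$
By (3.1) and (3.2), the limit superior of the right side is bounded independently of $\theta$. This is a contradiction if $C_0$ is large enough.

Finally, choose $\theta$ with $C_0\le\theta^{-\gamma}$ and iterate (3.3) down to a radius of order $N^\gamma$. Then (2.2) gives the asserted estimate with constant $CN^{C\gamma}$. Initial radii below that order need no iteration. For each $\gamma$, finitely many of the neighbourhoods from Step 3 cover $\mathcal I$. ∎

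## 4. The resolvent and its covariance

We use the parameters
$$
\mu_0=h^{10}\varepsilon^2\le\mu\le1,\qquad\ell=\mu^{-1/2},\qquad\mathsf r=h^3\ell\le N/h^2 .
$$
Let $G=(L+\mu)^{-1}$ and $R=R_\mu=\mu G$. Then $Rf(x)=E_xf(X_\tau)$, where $X$ is the walk generated by $-L$ and $\tau$ is an independent exponential time of mean $\ell^2$.

### 4.1 Green function bounds

In a regular configuration, $X$ is a symmetric discrete-time chain run at rate $Ch$. The Carne–Varopoulos bound for this chain reads $p_k(x,y)\le2e^{-|x-y|^2/8k}$. Hence, for $t\le N^2$,
$$
P_x\big(X\text{ leaves }B(x,h^2\sqrt{1+t})\text{ by time }t\big)\ \text{ is negligible}.\tag{4.1}
$$
Only the degrees inside the ball matter here. Since $P(\tau>h\ell^2)=e^{-h}$, the value $Rf(x)$ is determined by the configuration and by $f$ in $B(x,\mathsf r)$, up to a negligible multiple of $\|f\|_\infty$. We refer to this as *localization*.

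Define
$$
\Gamma_j(x)=(1+|x|)^{-d}\min(1+|x|,\ell)^j,\qquad
[v]_z=\operatorname*{osc}_{B(z,h^2)}v+\ell^{-1}\sup_{B(z,h^2)}|v| .
$$
For $j=0,1,2$ we have $\Gamma_j\le1$ and $\int_{\mathbb T}\Gamma_j\lesssim\ell^j$. Also $\int_{\mathbb T}\Gamma_1^2\lesssim1$, since $d\ge2$. A finitely supported function $\varphi$ is a *charge at $z$* if $|\sum\varphi w|\le[w]_z$ for all $w$.

**Lemma 4.** *Simultaneously in all the variables, and for all charges $\varphi$ at $z$,*
$$
G(x,y)\lesssim\Gamma_2(x-y),\qquad[G(x,\cdot)]_z\lesssim\Gamma_1(x-z),\qquad[G\varphi]_{z'}\lesssim\Gamma_0(z'-z).
$$

*Proof.* Apply the Euclidean Nash and Friedrichs inequalities to the mollification $\tilde v$, and use (2.2). For $1\le r\le N/10$,
$$
\sum v^2\le h^C\Big(r^2\mathcal E(v)+r^{-d}\big(\sum|v|\big)^2\Big).
$$
The last term can be omitted if $v$ is supported in a ball of radius $r$. Apply the inequality to the heat kernel $p_t(x,\cdot)$ of $X$, whose squared norm has derivative $-2\mathcal E$. This gives $p_{2t}(x,x)\le e^{-t/(h^Cr^2)}+h^Cr^{-d}$, so $p_t(x,y)\lesssim(1+t)^{-d/2}$ for $t\le N^2$. Integrating in time and using (4.1) gives the first bound.

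Next, suppose $Lv=f$ in $B(z,2r)$, with $h^3\le r\le\ell$. Let $v_i$ solve $Lv_i=f$ in $B(z,2^{-i}r)$ and vanish outside that ball. Stop when the radius is of order $h^3$. Friedrichs' inequality gives $\mathcal E(v_i)\lesssim(2^{-i}r)^{d+2}\|f\|_\infty^2$.

Apply Proposition 3 to each $v_i-v_{i+1}$. Apply it also to $v-v_0$, using Caccioppoli's inequality for $v$, and apply (2.2) to the last $v_i$. Summing,
$$
\operatorname*{osc}_{B(z,h^2)}v\lesssim r^{-1}\sup_{B(z,2r)}|v|+r\sup_{B(z,2r)}|f| .
$$
If $(L+\mu)v=0$ in $B(z,2r)$, it follows that $[v]_z\lesssim(1+r)^{-1}\sup_{B(z,2r+h^2)}|v|$. This is also trivially true for $r<h^3$.

Use this with $v=G(x,\cdot)$ and $r=\min(|x-z|,\ell)/10$ to get the second bound. That bound implies $|G\varphi(x)|\lesssim\Gamma_1(x-z)$. One more application, to $v=G\varphi$, gives the third. ∎

### 4.2 Changing the configuration

To compare configurations, let $V$ be a finite set containing all their vertices and any points at which we evaluate. Let $P$ be multiplication by $\mathbf 1_{\mathcal C}$ on $\mathbb R^V$. Define a symmetric matrix $H$ by
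$$
v\cdot Hv=\mathcal E(v)+\mu\sum_{x\in\mathcal C}v(x)^2+\sum_{x\in V\setminus\mathcal C}(v(x)-v(\pi x))^2 .
$$
Then $H^{-1}(x,y)=G(x,y)+\mathbf 1_{x=y\notin\mathcal C}$, so $H^{-1}$ also obeys Lemma 4. The extension of $Rf$ is $\mu H^{-1}Pf$.

For regular configurations, each term of $H$ and of $P$ depends only on the particles within distance $Ch$. If two configurations differ only within $10h$ of $z$, we therefore have
$$
|w\cdot(H'-H)v|\lesssim[v]_z[w]_z.\tag{4.2}
$$
Let $|f|\le1$, $v=Rf$ and $v'=R'f$. Lemma 4 gives $[v]_z\lesssim\mu\int\Gamma_1\lesssim\ell^{-1}$. The right side of
$$
H'(v'-v)=\mu(P'-P)f-(H'-H)v
$$
is thus $O_*(\ell^{-1})$ times a charge at $z$. Using also the resolvent identity for $H^{-1}$, we obtain
$$
|v'(y)-v(y)|\lesssim\ell^{-1}\Gamma_1(y-z),\qquad|G'(x,y)-G(x,y)|\lesssim\Gamma_1(x-z)\Gamma_1(z-y).\tag{4.3}
$$

Let $F^{(z)}$ be obtained from a functional $F$ by resampling the particles whose first vertex lies in the cell of $z$. Burkholder's inequality gives $\|F-\mathbb EF\|_p^2\le C_p\sum_z\|F-F^{(z)}\|_p^2$ for $p\ge2$. Since $\min(\Gamma_1(x-z),\Gamma_1(z-y))\le C\Gamma_1(x-y)$, it follows that
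$$
|v(y)-\mathbb Ev(y)|\lesssim\ell^{-1},\qquad|G(x,y)-\mathbb EG(x,y)|\lesssim\Gamma_1(x-y).\tag{4.4}
$$
By (4.3), these bounds remain true, with the same centring, after boundedly many particles are added.

### 4.3 Averaged operators

Let $\mathbb E^x$ be the unnormalized Palm expectation, characterized by $\mathbb E\sum_{x\text{ vertex}}F(x)=\int\mathbb E^xF(x)\,dx$. By Mecke's formula, it adds a particle with a vertex at $x$, integrated against a measure of bounded mass. Let $\mathbb E^{x,y}$ add two such particles. Define
$$
T_jf(x)=\mathbb E^x[\mathbf 1_{x\in\mathcal C}R^jf(x)]\quad(j=0,1,2),\qquad\bar m=T_01,\qquad\bar R=\bar m^{-1}T_1,
$$
$$
A_\mu=\mu(1-\bar R),\qquad K_\mu=\bar m^{-1}T_2-\bar R^2 .
$$
The graph contains a supercritical Gilbert graph with slightly smaller intensity and radius, so $c\le\bar m\le C$. The $T_j$ are symmetric and bounded on $L^1$ and $L^\infty$. The operator $\bar R$ is Markov. Both $A_\mu$ and $K_\mu$ annihilate constants and are symmetric with respect to $\bar m\,dx$. Operator norms are taken on $L^\infty$, so $\|A_\mu\|\le2\mu$.

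**Proposition 5.** $\|K_\mu\|\lesssim\mu$.

*Proof.* Let $|f|\le1$, $v=Rf$ and $w=v-\bar Rf$. By the definition of $\bar R$ and by (4.4),
$$
\mathbb E^y[\mathbf 1_{y\in\mathcal C}w(y)]=0,\qquad|w(y)|\lesssim\ell^{-1}.\tag{4.5}
$$
We have $\bar mK_\mu f(x)=\mathbb E^x[\mathbf 1_{x\in\mathcal C}Rw(x)]$. The vertices of the particle at $x$ contribute $O_*(\mu/\ell)$. By Mecke's formula, the others contribute
$$
\mu\int\mathbb E^{x,y}\big[\mathbf 1_{x,y\in\mathcal C}\,G(x,y)\,w(y)\big]\,dy .
$$
Replace $G(x,y)$ by $\mathbb EG(x,y)$, which is $O_*(1)$. By (4.4), the error is $\lesssim\mu\ell^{-1}\int\Gamma_1\lesssim\mu$. It now suffices to show that
$$
\big|\mathbb E^{x,y}[\mathbf 1_{x,y\in\mathcal C}w(y)]\big|\lesssim\ell^{-1}\Gamma_1(x-y).
$$
For $|x-y|\le h^2$ this follows from (4.5).

Otherwise, form a second configuration by deleting the particle at $x$ and resampling the particles within $3h$ of $x$. This leaves $\mathbf 1_{y\in\mathcal C}$ unchanged. By (4.3), it changes $w(y)$ by $O_*(\ell^{-1}\Gamma_1(x-y))$. The second configuration is independent of the original indicator $\mathbf 1_{x\in\mathcal C}$. After the replacement, the expectation therefore factorizes, and it vanishes by (4.5). ∎

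## 5. Dependence on the law

Let $Q$ be one of $\bar m$ (as a multiplication operator), $A_\mu$ and $K_\mu$. Let $b=1,\mu,\mu$ respectively, so that $\|Q\|\lesssim b$ in every admissible model. Write $\partial_\sigma$ for the derivative with respect to the intensity measure in the direction $\sigma$.

A *point model* has no dumbbells and has a continuous density $\varrho$. In a point model the $T_j$, and hence $Q$, preserve continuous functions. Indeed, a small enough move of the Palm point almost surely leaves the graph and $\mathcal C$ unchanged.

**Proposition 6.** *In a point model of size at most $1/h$:*

1. *For bounded densities of points $\sigma_i$, we have $\|\partial_{\sigma_1}\cdots\partial_{\sigma_k}Q\|\lesssim b\prod\|\sigma_i\|$.*
2. *For continuous $f$, replacing $\vartheta$ by $0$ changes $Qf$ by $O_*(b\|\vartheta\|_\infty\|f\|_\infty)$ in the supremum norm.*

*Proof.* **Step 1: a crude bound at every order.** Let $\|\sigma\|\le1$, where $\sigma$ is either a signed density of points or a nonnegative measure on dumbbells. The intensities $\nu+t\sigma$, $0\le t\le1/h$, are admissible.

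Take $|f|\le1$ and a bounded $\psi$. Let $F=\sum_{\mathcal C}\psi R^jf$, so that $\mathbb EF=\int\psi T_jf$. If $D_\omega$ is the change caused by adding the particle $\omega$, the Poisson perturbation formula reads
$$
\frac{d^k}{dt^k}\mathbb EF=\int\mathbb E[D_{\omega_1}\cdots D_{\omega_k}F]\,\sigma(d\omega_1)\cdots\sigma(d\omega_k).\tag{5.1}
$$
Let $z_i$ be the first vertex of $\omega_i$. For $I\subset\{1,\dots,k\}$, put $D_I=\prod_{i\in I}D_{\omega_i}$ and
$$
\Xi_I=\sum_{\text{orderings }(i_1,i_2,\dots)\text{ of }I}\ \prod_l\Gamma_0(z_{i_l}-z_{i_{l+1}}),
$$
with $\Xi_I=1$ if $|I|\le1$. If one position is fixed, the integral of $\Xi_I$ over the others is $O_*(1)$.

By locality, $D_IH$ and $D_IP$ vanish unless the $z_i$, $i\in I$, are within $Ch$ of one another. In that case, for nonempty $I$, the matrix $D_IH$ satisfies (4.2). The resolvent identity and the discrete product rule express $D_I(H^{-1})$ as a sum of boundedly many products
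$$
\pm H^{-1}(D_{I_1}H)H^{-1}\cdots(D_{I_l}H)H^{-1},\qquad I=I_1\sqcup\dots\sqcup I_l .
$$
Each factor is evaluated with some subset of the particles added. By Lemma 4, each interior $H^{-1}$ contributes a factor $\Gamma_0$ linking two consecutive groups. Hence all entries of $D_I(H^{-1})$ and $D_IP$ are $\lesssim\Xi_I$.

Now $F=\psi\cdot P(\mu H^{-1}P)^jf$ involves at most five matrices, each of dimension $O_*(N^d)$. Therefore
$$
|D_{\{1,\dots,k\}}F|\lesssim N^C\sum_{x\in V}|\psi(x)|\sum_{I_1\sqcup\dots\sqcup I_5=\{1,\dots,k\}}\Xi_{I_1}\cdots\Xi_{I_5},
$$
with $C$ independent of $k$. On the exceptional event, use the bound $2^k\sum_V|\psi|$ instead.

Insert these bounds into (5.1). If $x$ belongs to some $\omega_i$, integrate over $\omega_i$ last. Otherwise apply Mecke's formula, treating the particle of $x$ as one more deterministic particle. The result is at most $C_kN^C\|\psi\|_1$. Thus $t\mapsto T_j$ is smooth in operator norm, with $\|\partial_t^kT_j\|\le C_kN^C$.

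**Step 2: interpolation.** Since $\|T_j\|\le C$, Lemma 1 improves this to $\|\partial_t^kT_j\|\lesssim1$. As $\bar m\ge c$, we get $\|\partial_t^kQ\|\lesssim1$. Since $\|Q\|\lesssim b$ along the whole interval, a second application of Lemma 1 gives
$$
\|\partial_t^kQ\|\lesssim b.\tag{5.2}
$$
Polarization proves assertion 1.

For a signed dumbbell measure $\sigma$, define $\partial_\sigma=\partial_{\sigma^+}-\partial_{\sigma^-}$. Then (5.2) gives $\|\partial_\sigma Q\|\lesssim b\|\sigma\|$.

**Step 3: the edge rule.** Use the rule $s\vartheta$, $0\le s\le1$. For a unit vector $e$, the vertices $x$ and $x+re$ are adjacent exactly when $r\le r_s(x,e)$. By the implicit function theorem, $r_s$ is $C^1$ and $|\partial_sr_s|\le C\|\vartheta\|_\infty$.

As $s$ increases, each pair changes status at most once. Almost surely, distinct pairs change at distinct times. Write the increment of $F$ as a sum over these changes, apply the two-point Mecke formula, and substitute $r=r_s(x,e)$. This gives
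$$
\mathbb E_{s_2}F-\mathbb E_{s_1}F=\int_{s_1}^{s_2}\!\!\int\mathbb E_s\big[D_{(x,y,1)}F-D_{(x,y,0)}F\big]\,\varpi_s(dx,dy)\,ds,
$$
where $y=x+r_se$ and $\varpi_s=\frac12\varrho(x)\varrho(y)r_s^{d-1}\partial_sr_s\,dx\,de$.

The measure $\varpi_s$ is symmetric in $x$ and $y$, because the edge rule is. So $\sigma_s=\varpi_s\otimes(\delta_1-\delta_0)$ is a dumbbell measure with $\|\sigma_s\|\le C\|\vartheta\|_\infty$. In particular, $T_j$ is Lipschitz in $s$ in operator norm.

For continuous $f$ and $\psi$, the inner integral is continuous in $s$ by dominated convergence. By density, for every $s$, every continuous $f$ and every $\psi\in L^1$,
$$
\frac d{ds}\int\psi T_jf=\int\psi\,(\partial_{\sigma_s}T_j)f .
$$
The $T_j$ preserve both continuous functions and $L^1$. Together with the Lipschitz bound, this justifies the product and quotient rules. Hence the same identity holds for $Q$, and Step 2 proves assertion 2. ∎

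## 6. Expansion on the manifold

### 6.1 The coefficients

Let $Q^\alpha$ denote the operator in the flat model $\sigma=0$, $\vartheta=0$. By Lemma 2, $\bar m^\alpha-m(\alpha)$ is negligible. Proposition 6 and the remark after Lemma 1 show that $m$ is smooth.

Using coordinates in the centred fundamental domain of $\mathbb T$, define
$$
a_\mu(\alpha)=-\tfrac12m(\alpha)\,A^\alpha_\mu(y_1^2)(0),\qquad
k_\mu(\alpha)=-\tfrac12m(\alpha)\,K^\alpha_\mu(y_1^2)(0),\qquad
b_\mu=\int_{\mu_0}^\mu k_t\,dt .
$$

The operator $L_\mu=\mu(1-R_\mu)=\mu L(L+\mu)^{-1}$ satisfies $\partial_\mu L_\mu=\mu^{-2}L_\mu^2$. Averaging gives the Riccati equation
$$
\boxed{\ \partial_\mu A_\mu=\mu^{-2}A_\mu^2+K_\mu\ }\tag{6.1}
$$

**Lemma 7.** *The function $a$ is smooth. In every $C^k(\mathcal I)$ norm,*
$$
a_\mu,\,k_\mu=O_*(1),\qquad b_\mu=O_*(\mu),\qquad a_\mu=a+b_\mu+O_*(\varepsilon^2).
$$

*Proof.* Localization and Proposition 5 give $|a_\mu|+|k_\mu|\lesssim\mu\mathsf r^2\lesssim1$. Proposition 6 and Lemma 1 extend this to all derivatives in $\alpha$. The bound on $b_\mu$ follows.

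By translation and reflection invariance, $A^\alpha_\mu(y_1^2)$ is constant on $B_{N/4}$ up to a negligible error. So (6.1) shows that $\partial_\mu a_\mu-k_\mu$ is negligible. It remains to compare $a_{\mu_0}$ with $a$.

For the Gilbert graph, put $\phi(x)=E_x(X_\tau-x)_1$ and $s(x)=E_x(X_\tau-x)_1^2$. Define
$$
a^\infty_\mu=\frac\mu2\,\mathbb E\sum_{x\in\mathcal C_\infty\cap[0,1)^d}s(x).
$$
Apply (4.1) with each $N'\ge N$ in place of $N$. This shows that $\phi$ and $s$ have all moments, and that $a_\mu-a_\mu^\infty$ is negligible.

The convergence $a_\mu^\infty\to a$ is classical [DFGW], and we recall the argument. Conditioning on the first jump gives $\mu\phi+L(x_1+\phi)=0$ and
$$
\mu s(x)=\sum_{y\sim x}\big[s(y)-s(x)+2(y-x)_1\phi(y)+(y-x)_1^2\big].
$$
Averaging these equations gives
$$
a^\infty_\mu=\langle\nabla x_1,\nabla(x_1+\phi)\rangle=\inf_{\phi'}\big(\|\nabla(x_1+\phi')\|^2+\mu\|\phi'\|^2\big),
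$$
which decreases to $a$ as $\mu\downarrow0$.

For small $\mu$, take $N=1/\mu$. The bound on $k_\mu$ then gives $|a^\infty_\mu-a^\infty_{\mu/2}|\le C_\gamma\mu^{1-\gamma}$. Summing over dyadic scales gives the same bound for $|a_\mu^\infty-a|$. Thus $|a_{\mu_0}-a|\lesssim\varepsilon^2$, and the remark after Lemma 1 finishes the proof. ∎

### 6.2 Charts

Rescale $M$ by $N$ and define $\mathcal C$, $\bar m$, $\bar R$, $A_\mu$ and $K_\mu$ as before. Equation (6.1) still holds. Derivatives and integrals of functions on $M$ refer to the original metric, and we write $\langle u,w\rangle=\int_Muw\,\bar m\,d\mathrm{vol}$.

Fix $x_0\in M$, put $\alpha=\rho(x_0)$, and use the coordinates $y\mapsto\exp_{x_0}(\varepsilon y)$. Let $\chi$ be a radial cutoff at scale $\mathsf r$, equal to one on $B_{10\mathsf r}$ and supported in $B_{20\mathsf r}$. Define a point model by
$$
\varrho(y)=\alpha+\chi(y)\big((\rho\sqrt{\det g})(\varepsilon y)-\alpha\big),\qquad
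\vartheta(y,y')=\chi(y)\chi(y')\big(N^2\mathsf d^2(\varepsilon y,\varepsilon y')-|y-y'|^2\big).
$$
The function $\mathsf d^2$ is smooth and symmetric near the diagonal, so
$$
\mathsf d^2(x,x')=g_{(x+x')/2}(x-x',x-x')+O(|x-x'|^4).
$$
In normal coordinates $g=\mathrm{Id}+O(|x|^2)$. Hence
$$
\varrho=\alpha+\varepsilon\chi\,\nabla\rho(x_0)\cdot y+O(\varepsilon^2\mathsf r^2),\qquad\|\vartheta\|_{C^1}=O(\varepsilon^2\mathsf r^2).
$$

This model has size $O(h^{-2})$ and agrees with the manifold graph on $B_{10\mathsf r}$. The geometric conclusions of Section 2 therefore hold on $M$. By localization, so do the pointwise resolvent estimates. Also, $Qf(x_0)$ agrees with its value in the model up to a negligible error.

Let $Q^{\alpha,i}$ be the derivative at the flat model in the direction $\chi y_i\,dy$. Proposition 6 gives $\|Q^{\alpha,i}\|\lesssim b\ell$ and, for continuous $f$,
$$
Qf(x_0)=Q^\alpha(\chi f)(0)+\varepsilon\sum_i\partial_i\rho(x_0)\,Q^{\alpha,i}(\chi f)(0)+O_*\big(b\varepsilon^2\ell^2\|\chi f\|_\infty\big),\tag{6.2}
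$$
up to a negligible multiple of $\|f\|_\infty$. By the symmetry $y\mapsto-y$, the first functional vanishes on odd functions and the second on even functions. Taking $Q=\bar m$, $f=1$ and $\ell=1$ gives
$$
\bar m=m(\rho)+O_*(\varepsilon^2).\tag{6.3}
$$

**Proposition 8.** *Let $(Q,q)$ be $(A_\mu,a_\mu)$ or $(K_\mu,k_\mu)$. For smooth $u$ and $w$,*
$$
\Big|\langle w,Qu\rangle-\varepsilon^2\int_Mq(\rho)\nabla u\cdot\nabla w\Big|\lesssim\varepsilon^4\ell^2\|u\|_{C^4}\|w\|_{C^4},\tag{6.4}
$$
$$
\|Qu-\varepsilon^2\mathcal A[q]u\|_\infty\lesssim\varepsilon^3\ell\,\|u\|_{C^4}.\tag{6.5}
$$
*These estimates and (6.3) are uniform over bounded subsets of $C^\infty(M;\mathcal I)$ for $\rho$.*

*Proof.* Put $f_{x_0}=(u-u(x_0))(w-w(x_0))$. Since $Q$ is symmetric and $Q1=0$,
$$
\langle w,Qu\rangle=-\frac12\int_M\bar m(x_0)\,Qf_{x_0}(x_0)\,d\mathrm{vol}(x_0).
$$
In the chart, $f_{x_0}$ is the sum of a quadratic term, a cubic term and a remainder $O_*(\varepsilon^4\ell^4)$. In (6.2), the functional $Q^\alpha$ annihilates the cubic term, and $Q^{\alpha,i}$ annihilates the quadratic term.

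By the symmetries of the cube, $Q^\alpha$ sends the quadratic term to $-2\varepsilon^2(q/m)\nabla u\cdot\nabla w$. Every other contribution is $O_*(\mu\varepsilon^4\ell^4)$. With (6.3), this proves (6.4).

Next, apply (6.2) to $u-u(x_0)$. By symmetry, $Q^{\alpha,i}(\chi y_j)(0)=\beta(\alpha)\delta_{ij}$. Proposition 6 gives $\|\beta\|_{C^k}\lesssim1$ for every $k$. Therefore
$$
Qu=\varepsilon^2\mathcal A[q]u+\varepsilon^2m(\rho)^{-1}Y\cdot\nabla u+O_*(\varepsilon^3\ell\|u\|_{C^4}),\qquad Y=(m\beta+q')(\rho)\nabla\rho .
$$
Integrate against $w\bar m$ and compare with (6.4). For fixed $u$, this gives $\|Y\cdot\nabla u\|_{H^{-d-4}}\lesssim\varepsilon\ell$. Every positive Sobolev norm of $Y\cdot\nabla u$ is $O_*(1)$. Sobolev interpolation and embedding then give $\|Y\cdot\nabla u\|_\infty\lesssim\varepsilon\ell$.

Apply this to finitely many functions whose gradients span every tangent space. We get $\|Y\|_\infty\lesssim\varepsilon\ell$, which proves (6.5). ∎

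## 7. Integrating the Riccati equation

Let $u$ and $w$ be normalized eigenfunctions of $\mathcal A[a]$ with the same eigenvalue $\lambda$. Put
$$
\Lambda_\mu=\frac{\mu\,\varepsilon^2\lambda}{\mu+\varepsilon^2\lambda},\qquad p^u_\mu=(A_\mu-\Lambda_\mu)u .
$$

**Proposition 9.** *For $\mu_0\le\mu\le1$,*
$$
\|p_\mu^u\|_\infty\lesssim(1+\lambda)^C(\varepsilon^3+\varepsilon^2\mu),\tag{7.1}
$$
*uniformly in $\lambda$. For fixed $\lambda$,*
$$
|\langle w,p^u_{\mu_0}\rangle|\lesssim\varepsilon^4.\tag{7.2}
$$

*Proof.* Since $\partial_\mu\Lambda_\mu=\mu^{-2}\Lambda_\mu^2$, equation (6.1) gives
$$
\partial_\mu p_\mu^u=\mu^{-2}(A_\mu+\Lambda_\mu)p^u_\mu+K_\mu u.\tag{7.3}
$$
Set $e_\mu=p_\mu^u-\varepsilon^2\mathcal A[b_\mu]u$. Localization gives $\|A_\mu f\|_\infty\lesssim\mu\varepsilon\ell\|f\|_{C^1}$. With Lemma 7 and (6.5), we obtain
$$
\partial_\mu e_\mu=\mu^{-2}(A_\mu+\Lambda_\mu)e_\mu+O_*(\varepsilon^3\mu^{-1/2}),\qquad e_1=O_*(\varepsilon^3).
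$$
By elliptic regularity, the constants are polynomial in $1+\lambda$.

The operator $-A_\mu=\mu(\bar R-1)$ is a Markov generator, and $\Lambda_\mu\ge0$. As $\mu$ decreases, the homogeneous equation therefore contracts the supremum norm. Since $\mu^{-1/2}$ is integrable, $\|e_\mu\|_\infty\lesssim(1+\lambda)^C\varepsilon^3$. This proves (7.1).

By the symmetry of $A_\mu$, equation (7.3) also gives
$$
\partial_\mu\langle w,p_\mu^u\rangle=\mu^{-2}\langle p^w_\mu,p^u_\mu\rangle+2\mu^{-2}\Lambda_\mu\langle w,p^u_\mu\rangle+\langle w,K_\mu u\rangle .
$$
Set $z_\mu=\langle w,p^u_\mu\rangle-\varepsilon^2\int b_\mu(\rho)\nabla u\cdot\nabla w$. Using (7.1), (6.4) and $\varepsilon^2\le\mu$, we get
$$
\partial_\mu z_\mu=2\mu^{-2}\Lambda_\mu z_\mu+O_*(\varepsilon^4/\mu).
$$
The eigenvalue equation, Lemma 7, (6.3) and (6.4) give $z_1=O_*(\varepsilon^4)$. Integrate down to $\mu_0$, where $b_{\mu_0}=0$. The homogeneous equation again contracts, and the source costs only a logarithm. This proves (7.2). ∎

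## 8. Proof of the theorem

We have already shown that $m$ and $a$ are positive and smooth.

### 8.1 The random quadratic form

On $\mathcal C$, define
$$
\phi^u_\mu=\mu^{-1}(L_\mu-\Lambda_\mu)u=(\bar Ru-Ru)+\mu^{-1}p_\mu^u .
$$
Apply (4.5) in the chart at $x$ to $f=\chi\,(u-u(x))$, which has size $O_*(\varepsilon\ell\|u\|_{C^1})$. Together with (7.1), this bounds every Palm $L^p$ norm of $\phi_\mu^u(x)$ by $O_*(\varepsilon(1+\lambda)^C)$. Mecke's formula and Markov's inequality give
$$
\max_{\mathcal C}|\phi_\mu^{u_j}|\lesssim\varepsilon(1+\lambda_j)^C.\tag{8.1}
$$
By Weyl's law, after increasing $C$, this holds for all $j$ simultaneously.

For $u,w\in E$, define
$$
F_\mu(u,w)=\varepsilon^{-2}\big(w,(L_\mu-\Lambda_\mu)u\big),\qquad\tilde F_\mu=(1+\varepsilon^2\lambda/\mu)^2F_\mu .
$$
Since $\mathbb EF_\mu(u,w)=\varepsilon^{-2}\langle w,p^u_\mu\rangle$, the bound (7.2) says that
$$
|\mathbb E\tilde F_{\mu_0}|\lesssim\varepsilon^2.\tag{8.2}
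$$
The equation $\partial_\mu L_\mu=\mu^{-2}L_\mu^2$ gives the exact identity
$$
\partial_\mu\tilde F_\mu(u,w)=(1+\varepsilon^2\lambda/\mu)^2\,\varepsilon^{-2}(\phi^u_\mu,\phi^w_\mu).\tag{8.3}
$$
By the symmetry of $R$, we also have
$$
F_\mu(u,w)=\varepsilon^d\sum_{x\in\mathcal C}\Big(\frac\mu{2\varepsilon^2}E_x\big[(u(X_\tau)-u(x))(w(X_\tau)-w(x))\big]-\frac{\Lambda_\mu}{\varepsilon^2}u(x)w(x)\Big).\tag{8.4}
$$

Both (8.3) and (8.4) have the form $\varepsilon^d\sum\xi(x)$ with $|\xi|\lesssim1$. Up to negligible errors, $\xi(x)$ depends only on the points within rescaled distance $C\mathsf r$ of $x$.

Partition $M$ into cells at scale $\mathsf r$, and split them into boundedly many independent families. Burkholder's inequality shows that such a sum is within $O_*((\varepsilon\ell)^{d/2})$ of its mean in every $L^p$. Write $X^\circ=X-\mathbb EX$. Integrating (8.3) gives
$$
\|\tilde F_{\mu_0}^\circ-\tilde F^\circ_\mu\|_p\lesssim\varepsilon^{d/2}\int_{\mu_0}^\mu t^{-d/4}\,dt.\tag{8.5}
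$$
Take $\mu=1$ and use $\|\tilde F_1^\circ\|_p\lesssim\varepsilon^{d/2}$. With (8.2), we obtain
$$
|\tilde F_{\mu_0}|\lesssim\varepsilon^{d/2}+\varepsilon^2.\tag{8.6}
$$

### 8.2 Eigenvalues

Let $S=\varepsilon^{-2}L_{\mu_0}$. Its eigenvalues are $\varphi(\lambda_j^\varepsilon)$, where $\varphi(t)=t/(1+h^{-10}t)$. By (8.1), (6.3) and the preceding concentration bound, for the inner product on $\mathcal C$,
$$
\|(S-\varphi(\lambda_j))u_j\|\lesssim\varepsilon(1+\lambda_j)^C,\qquad(u_i,u_j)=\delta_{ij}+O_*(\varepsilon).\tag{8.7}
$$
The second estimate is for fixed $i$ and $j$.

Fix $\lambda_*>0$ outside the spectrum of $\mathcal A[a]$. We claim that, w.o.p., the graph and the limit operator have the same number of eigenvalues in $[0,\lambda_*]$. By (8.7) and min–max, the graph has at least as many.

Suppose it has more. Then its spectral subspace for $[0,\lambda_*]$ contains a unit vector $v$ orthogonal to every $u_j$ with $\lambda_j<\lambda_*$. For the remaining $j$, (8.7) gives $|(v,u_j)|\lesssim\varepsilon(1+\lambda_j)^C$. Expanding in eigenfunctions, we find that $|(v,f)|\lesssim\varepsilon\|f\|_{C^k}$ for some fixed $k$ and all smooth $f$.

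Take a smooth partition of unity $(\chi_i)$ on $M$ at scale $\delta=h^{-C_1}$, with $C_1$ large. Put $f=\sum c_i\chi_i$, where $c_i$ is the average of $v$ over the vertices of $\mathcal C$ in the ball supporting $\chi_i$. Then $\|f\|_{C^k}\lesssim1$. By (2.2) and the Euclidean Poincaré inequality,
$$
\|v-f\|^2\le h^C\delta^2\lambda_*=o(1).
$$
So $(v,f)\to1$, which contradicts $|(v,f)|\lesssim\varepsilon$. This proves the claim.

Let $\Pi$ be the spectral projection for $\{\lambda_j^\varepsilon:j\in J\}$. By the claim, the rest of the graph spectrum stays a fixed distance from $\lambda$. So (8.7) gives $\|(1-\Pi)u\|\lesssim\varepsilon$ for normalized $u\in E$. For normalized $u,w\in E$, it follows that
$$
\big(\Pi w,(S-\varphi(\lambda))\Pi u\big)=F_{\mu_0}(u,w)-\big((1-\Pi)w,(S-\varphi(\lambda))u\big)=F_{\mu_0}(u,w)+O_*(\varepsilon^2).
$$
The vectors $\Pi u_j$, $j\in J$, form a basis of the range of $\Pi$, with Gram matrix $\mathrm{Id}+O_*(\varepsilon)$. By (8.6), $F_{\mu_0}=O_*(\varepsilon)$. Orthonormalizing the basis therefore costs only $O_*(\varepsilon^2)$. Since $\tilde F_{\mu_0}=F_{\mu_0}/\varphi'(\lambda)$, we conclude that
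$$
(\lambda_j^\varepsilon-\lambda)_{j\in J}=\big(\text{ordered eigenvalues of }\tilde F_{\mu_0}\text{ on }E\big)+O_*(\varepsilon^2).\tag{8.8}
$$
With (8.6), this proves the eigenvalue estimate in (A). Taking the trace and the expectation, and using (8.2), proves (B).

### 8.3 Eigenvectors

A unit eigenvector for $\lambda_j^\varepsilon$, $j\in J$, has the form $v=\Pi u$ with $u\in E$ of bounded norm. The difference $f=v-u$ satisfies $\|f\|\lesssim\varepsilon$.

Let $R=R_{\mu_0}$ and $t=(1+h^{-10}\lambda_j^\varepsilon)^{-1}$, so that $Rv=tv$. By (8.1) and the eigenvalue estimate, $\|Rf-tf\|_\infty\lesssim\varepsilon$. Since $R$ is Markov, $\|R^df-t^df\|_\infty\lesssim\varepsilon$.

By Lemma 4, the kernel of $R$ with respect to the measure $\varepsilon^d\sum_{\mathcal C}\delta_x$ is $O_*((\varepsilon+\mathsf d(x,y))^{2-d})$. Its $L^{d/(d-1)}$ norm in either variable is thus $O_*(1)$. Applying Young's inequality $d$ times gives $\|R^df\|_\infty\lesssim\|f\|$. Hence $\|v-u\|_\infty\lesssim\varepsilon$.

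Independent samples are obtained by conditioning the Poisson process to have exactly $n$ points. That event has probability at least $cn^{-1/2}$, so events that hold w.o.p. still do so after conditioning. This completes the proof of (A).

### 8.4 The central limit theorem

Let $d\le3$ and $\delta=10^{-3}$. Choose $\mu$ so that $N^\delta\le\ell\le N^{2\delta}$. The function $t^{-d/4}$ is integrable at zero, and $2>d/2$. So (8.2) and (8.5) give, for some $c>0$,
$$
\varepsilon^{-d/2}\|\tilde F_{\mu_0}-F_\mu^\circ\|_2\le N^{-c}.\tag{8.9}
$$
By (8.8), it suffices to prove that $\varepsilon^{-d/2}F_\mu^\circ$ has a Gaussian limit. Fix a linear combination of its entries. By (8.4), this is a centred sum $\varepsilon^{d/2}(\sum\xi(x))^\circ$ of local scores with $|\xi|\lesssim1$. Here $\xi=0$ outside $\mathcal C$.

*Higher cumulants.* Group the localized scores into cells at scale $\mathsf r$. The cell sums have a dependency graph of bounded degree. The $k$-th cumulant is therefore
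$$
O_*\big((\varepsilon\ell)^{-d}(\varepsilon^{d/2}\ell^d)^k\big),
$$
which tends to zero for every $k\ge3$.

*Convergence of the variance.* By Mecke's formula, with integrals taken in the rescaled volume, the variance is
$$
\varepsilon^d\int\Big(\mathbb E^x\xi(x)^2+\int\big(\mathbb E^{x,y}[\xi(x)\xi(y)]-\mathbb E^x\xi(x)\,\mathbb E^y\xi(y)\big)\,dy\Big)dx .
$$
Only $y$ within distance $C\mathsf r$ of $x$ contributes. In the chart at $x$, couple the graph on a ball of radius $C'\mathsf r$ to the Gilbert graph of intensity $\rho(x)$. The coupling fails with probability $O_*(\varepsilon\ell^{d+1})$. The exception is a shell of points $y$, of volume $O_*(\varepsilon^2\ell^2)$, on which the two rules disagree about the edge $xy$.

In (8.4), freeze $u$, $w$ and their gradients at $x$, and replace $\varepsilon^{-2}\Lambda_\mu$ by $\lambda$. This changes the scores by $O_*(\varepsilon\ell)$. The variance thus equals
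$$
\Sigma(\mu)+O_*(\varepsilon\ell^{2d+1}),
$$
where $\Sigma(\mu)$ is the integral over $M$ of the corresponding Gilbert-graph expression. The quantity $\Sigma(\mu)$ does not depend on $N$.

If $N\le N'\le N^2$, the choice $\ell=N^{2\delta}$ is allowed for both $N$ and $N'$. By (8.9), the normalized variances for $\tilde F_{\mu_0}$ at $N$ and at $N'$ therefore differ by $O(N^{-c'})$ for some $c'>0$. This bound is summable under repeated squaring of $N$, so the variances converge. The method of moments and the Cramér–Wold device now give a centred Gaussian limit $Z$.

*Nondegeneracy.* We use a Cramér–Rao argument; compare the interpretation of the variance in [LGLS]. Put
$$
\psi=a'(\rho)|\nabla u|^2-\lambda m'(\rho)u^2,\qquad I=\int_M\rho\psi^2 .
$$
The ratio $m(\alpha)/\alpha$ is the percolation probability, which is positive and nondecreasing. Hence $m'>0$. At a maximum of $|u|$ we therefore have $\psi<0$, and so $I>0$.

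Keep $u$ and $\lambda$ fixed in the statistic $F_\mu(u,u)$, and change the density to $\rho_t=\rho(1+t\varepsilon^{d/2}\psi)$. By (6.3) and (6.4),
$$
\mathbb E_{\rho_t}F_\mu(u,u)=\int_M\big(a_\mu(\rho_t)|\nabla u|^2-\lambda m(\rho_t)u^2\big)+O_*(\varepsilon^2\ell^2).
$$
By Lemma 7, the mean changes by $\varepsilon^{d/2}(tI+o(1))$. The likelihood ratio of the two Poisson laws has variance $e^{t^2I}-1$. Cauchy–Schwarz gives
$$
\operatorname{Var}Z(u,u)\ge\frac{t^2I^2}{e^{t^2I}-1}.
$$
Letting $t\to0$ yields $\operatorname{Var}Z(u,u)\ge I$. This proves (C). ∎
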